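\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{defn}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem*{rem}{Remark}

\newcommand{\mf}{\mathfrak}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\kk}{\Bbbk}
\newcommand{\fil}{\mathcal{F}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Lie}{\operatorname{Lie}^c}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\half}{\tfrac{1}{2}}
\newcommand{\hh}{[\![\hbar]\!]}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\newcommand{\hC}{\widehat C}

\begin{document}

\title{On deformation quantization of quasi-Poisson manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

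\begin{abstract}
We prove that a quasi-Poisson manifold has a deformation quantization, for any Drinfeld associator, whenever the action preserves a linear connection. This covers all proper actions, and so all quasi-Poisson manifolds of compact groups. The same method proves the conjecture of Enriquez and Etingof for an arbitrary invariant trivector, and quantizes all proper Poisson actions of Poisson-Lie groups. The quasi-Poisson structure is turned into a twist of Tamarkin's Lie bialgebra of polydifferential operators, and the twist is quantized by fusion and reduction.
\end{abstract}
\maketitle

\section{Introduction}

This paper rests on the fact that an invariant connection lets us rewrite a quasi-Poisson structure as a twist of a Lie bialgebra made of polydifferential operators. Such a twist can be quantized by algebraic means.

Enriquez and Etingof \cite{EE1} defined a quantization of a quasi-Poisson manifold \cite{AKSM} to be an invariant star product which is associative up to an associator. They pointed out that it need not exist, and conjectured that it does when the manifold is a principal bundle. For the trivial associator, existence follows from the work of Kontsevich \cite{Ko} and Dolgushev \cite{Do}, given an invariant connection. For a group acting on itself the problem is that of twist quantization of $r$-matrices, studied in \cite{EK,EH}. Halbout \cite{Ha} treated principal bundles when the invariant trivector has the form $[r,r]$, at the price of replacing the Lie algebra by a formal deformation.

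Li-Bland and \v Severa \cite[Theorem 3]{LS} quantized, for any Drinfeld associator, the quasi-Poisson algebras that arise by fusion and reduction from those with zero bracket and coisotropic stabilizers. Their star products on moduli spaces of flat connections were studied further in \cite{KKMP,Pu}.

Our main result (Theorem \ref{thm:main}) needs no such presentation. It quantizes every quasi-Poisson structure on a manifold with an invariant connection, with the given Drinfeld associator and the undeformed action. Theorem \ref{thm:EE} does the same for an arbitrary invariant trivector and a suitable associator, and so proves the conjecture of Enriquez and Etingof, which we read in the smooth category as in \cite{Ha}. Theorem \ref{thm:actions} quantizes proper Poisson actions.

We follow the plan of Tamarkin's proof of formality \cite{Ta}, which Halbout also used. The Hopf algebra of polydifferential operators is dequantized to a Lie bialgebra, which is compared with polyvector fields by the argument of Dolgushev, Tamarkin and Tsygan \cite{DTT}. For the quantization functor we take that of \v Severa \cite{Se}, and we extend his treatment of twists. There are two new ingredients. One is a cocommutative coalgebra which produces exactly the given associator (Theorem \ref{thm:twist}). The other is an equivariant form of the comparison of \cite{DTT}, using jets along the diagonal (Proposition \ref{prop:qis}).

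The hypothesis on the connection cannot simply be dropped (Example \ref{ex:no}). It is not necessary either, as the quasi-Poisson-commutative manifolds of \cite{LS} show, and Corollary \ref{cor:main} combines the two results. Our star products are far less explicit than those of \cite{LS}. We do not classify them, and we do not treat moment maps.

\section{Cocommutative coalgebras and twists}\label{sec:twists}

We work over $\kk=\mathbb R$ or $\mathbb C$. Vector spaces are $\mathbb Z$-graded and Koszul signs are implicit. Wedge products are sums over permutations, so that $x\wedge y=x\otimes y-y\otimes x$.

Let $\g$ be a finite-dimensional real Lie algebra and let $Z\in(\bigwedge^3\g)^\g$; tensors may have coefficients in $\kk$. An \emph{associator for $Z$} is an invariant element
$$\Psi=1+\tfrac{\hbar^2}{6}Z+O(\hbar^3)\in(U\g)^{\otimes3}\hh$$
satisfying the pentagon and counit axioms. It serves as the associativity constraint $(W_1\otimes W_2)\otimes W_3\to W_1\otimes(W_2\otimes W_3)$ for $\g$-modules. We fix a Drinfeld associator $\Phi$ over $\kk$. If $t\in(S^2\g)^\g$ then $\Phi_t=\Phi(\hbar t^{1,2},\hbar t^{2,3})$ is an associator for $\phi=\frac14[t^{1,2},t^{2,3}]$, and it defines the Drinfeld category.

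A Lie bialgebra $(\h,\delta)$ is \emph{filtered} if it has an exhaustive filtration $0=\fil_{-1}\subset\fil_0\subset\fil_1\subset\cdots$ which the bracket preserves and $\delta$ lowers by one. A connected bialgebra is \emph{filtered} if it has such a filtration which the product and $\Delta$ preserve and $\Delta-\Delta^{op}$ lowers by one.

Let us recall the quantization of $\h$ from \cite{Se}. A \emph{dimodule} is an $\h$-module $W$ with a map $\lambda:W\to\h\otimes W$, $\lambda(w)=w_{-1}\otimes w_0$, such that
\begin{align}
\lambda(xw)&=\delta(x)(1\otimes w)+(\ad_x\otimes1+1\otimes x)\lambda(w),\label{eq:dy1}\\
(1-\sigma_{12})(1\otimes\lambda)\lambda&=(\delta\otimes1)\lambda,\label{eq:dy2}
\end{align}
where $\sigma_{12}$ is the flip. Dimodules have the infinitesimal braiding
$$t_\h(v\otimes w)=w_{-1}v\otimes w_0+v_0\otimes v_{-1}w.$$
Let $Q=U\h$ with $\lambda(1)=0$. Since $t_\h$ lowers the filtration, $\Phi$ and $e^{t_\h/2}$ make the tensor powers of $Q$ a braided monoidal category, with no need for $\hbar$. In this category $Q$ is a cocommutative coalgebra, and $F(W)=W/\h W$ is a braided comonoidal functor. The coproduct of $Q$ induces isomorphisms
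$$\tau:F(Y\otimes Q\otimes W)\to F(Y\otimes Q)\otimes F(Q\otimes W).$$
The maps $F(1\otimes\epsilon\otimes1)\circ\tau^{-1}$ make $H(\h)=F(Q\otimes Q)$ a Hopf algebra. For any cocommutative coalgebra $Y$ they also make $F(Y\otimes Q)$ a right $H(\h)$-module coalgebra \cite[Theorem 1 and the remark on twists]{Se}. The coproducts here come from fusion followed by reduction, dually to \cite{LS}.

We identify $H(\h)$ with the vector space $U\h$ by $u\mapsto[1\otimes u]$. For $x\in\h$ we have
\begin{equation}\label{eq:Delta}
\Delta x=x\otimes1+1\otimes x+\half\delta x+(\text{terms with at least two cobrackets}).
\end{equation}

\begin{thm}[{\cite[Section 5]{Se}, \cite[Section 4]{EE2}}]\label{thm:deq}
The structure maps of $H(\h)$ are universal series in the structure maps of the co-Poisson Hopf algebra $U\h$, and conversely. The functor $\h\mapsto H(\h)$ is an equivalence between filtered Lie bialgebras and filtered connected bialgebras.
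\end{thm}

The references have a formal parameter in front of $\delta$. One applies them to the Rees modules and then sets the parameter to $1$.

If $p\in\h$ and $\delta p=0$ then right multiplication by $p$ is an endomorphism of the dimodule $Q$. Naturality of $\tau$ gives
\begin{equation}\label{eq:prim}
[y\otimes u]\cdot p=[y\otimes up],\qquad p\cdot[u\otimes v]=-[up\otimes v].
\end{equation}
Hence $U(\ker\delta)$ is a Hopf subalgebra of $H(\h)$, and the derivation $\ad_p$ of $\h$ induces on $H(\h)$ the commutator with $p$.

Suppose now that $\h$ has a differential $d$. Then $C(\h)=S^{\geq1}(\h[-1])$, with the Schouten bracket and the differential $d-\delta$, is a dg Gerstenhaber algebra.

\begin{defn}
Let $\h$ be concentrated in degrees $\geq0$, and let $\rho:\g\to\h^0$ be a morphism of Lie algebras with $\delta\rho=d\rho=0$. A \emph{classical twist} is an invariant element $\Pi\in\hbar\, C(\h)^2\hh$ such that
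\begin{equation}\label{eq:ctw}
(d-\delta)\Pi+\half[\Pi,\Pi]+\hbar^2\rho(Z)=0.
\end{equation}
A \emph{quantum twist for $\Psi$} is a pair of invariant elements $\alpha\in\hbar H^1\hh$ and $J\in1+\hbar(H^0\otimes H^0)\hh$, where $H=H(\h)$, such that
\begin{equation}\label{eq:qtw}
\begin{gathered}
d\alpha+\alpha^2=0,\qquad dJ+(\alpha\otimes1+1\otimes\alpha)J=J\Delta(\alpha),\\
\rho(\Psi)J^{1,2}J^{12,3}=J^{2,3}J^{1,23}.
\end{gathered}
\end{equation}
\end{defn}

\begin{thm}\label{thm:twist}
Let $Z=\phi$, and let $d=\ad_{m_0}$, where $m_0\in\h^1$, $\delta m_0=0$ and $[m_0,m_0]=0$. Suppose that $\Pi$ is a classical twist with $\Pi\equiv\hbar a_1$ mod $\hbar^2$, where $a_1\in\h^1$. Then there is a quantum twist for $\Phi_t$ with $\alpha\equiv\hbar a_1$ and $J\equiv J^{2,1}$ mod $\hbar^2$.
\end{thm}
\begin{proof}
Write $m_0+\Pi=b+r$ with $b\in\h^1\hh$ and $r\in(\bigwedge^2\h^0)\hh$. Equation \eqref{eq:ctw} splits into
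\begin{equation}\label{eq:split}
[b,b]=0,\qquad\delta b+\ad_br=0,\qquad-\delta r+\half[r,r]+\hbar^2\rho(\phi)=0.
\end{equation}
Let $Y=U\h\hh$, with $\lambda$ determined by \eqref{eq:dy1} and by
$$\lambda(1)=R:=r-\tfrac{\hbar}{2}\rho(t).$$
The difference of the two sides of \eqref{eq:dy2} is an $\h$-linear map, and its value at $1$ is
$$(1-\sigma_{12})(1\otimes\delta)R-(\delta\otimes1)R+[R^{1,2},R^{2,3}]-[R^{2,1},R^{1,3}]+[R^{1,3},R^{2,3}].$$
The terms with $r$ alone give $-\delta r+\half[r,r]$. The mixed terms cancel because $r$ is invariant. The terms with $t$ alone give $\hbar^2\rho(\phi)$. The sum vanishes by \eqref{eq:split}, so $Y$ is a dimodule.

Right multiplication by $x\in\h\hh$ commutes with $\lambda$ if and only if $\delta x+\ad_xR=0$. This holds for $x\in\rho(\g)$ and for $x=b$. Let $\tilde\g=\g\oplus\kk\partial$, with $\partial$ central of degree $1$, and put $\rho(\partial)=b$. Then $\tilde\g$ acts on the dimodule $Y$ by $x\cdot u=-u\rho(x)$. We let it act trivially on $Q$.

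We give dimodules with a commuting $\tilde\g$-action the infinitesimal braiding $t_\h+\hbar t$. Modulo $\hbar$ we have $Y=Q$, so series in this braiding converge $\hbar$-adically on tensor products of $Y$ and $Q\hh$, and $\tau$ is invertible. The usual coproduct of $Y$ is a morphism, and
$$(t_\h+\hbar t)(1\otimes1)=R+R^{2,1}+\hbar\rho(t)=0.$$
Since $1$ generates $Y$, the infinitesimal braiding vanishes on the image of the coproduct. Thus $Y$ is a cocommutative coalgebra in the braided category defined by $\Phi$. The map $F(W\otimes W')\to F(W)\otimes F(W')$ kills $t_\h$, so $F$ is a braided comonoidal functor to the Drinfeld category of $\tilde\g$.

It follows that $N=F(Y\otimes Q)$ is a right $H$-module coalgebra in the Drinfeld category of $\tilde\g$. It is a free $H\hh$-module on $e=[1\otimes1]$, as this is true modulo $\hbar$. Define $\alpha$ and $J$ by
$$\partial\cdot e=e\cdot(m_0+\alpha),\qquad\Delta e=(e\otimes e)\cdot J.$$
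By \eqref{eq:prim}, $x\cdot e=e\cdot\rho(x)$ for $x\in\g$. So $\alpha$ and $J$ are invariant. The equations \eqref{eq:qtw} say that $\partial^2=0$, that $\partial$ is a coderivation, and that $\Delta$ is coassociative in the Drinfeld category.

It remains to compute modulo $\hbar^2$. There $b\equiv m_0+\hbar a_1$ lies in $\ker\delta$, so $\partial\cdot e=[1\otimes b]\equiv e\cdot b$ and $\alpha\equiv\hbar a_1$. Also $R$ lies in $\ker\delta\otimes\ker\delta$. The infinitesimal braidings therefore preserve tensor powers of $U(\ker\delta)$ and are divisible by $\hbar$ on them. Hence $\Phi$ does not contribute to $\Delta e$, and the single crossing in the coproduct of $Y\otimes Q$ gives
\begin{equation}\label{eq:J1}
J\equiv1-R/2\mod\hbar^2.
\end{equation}
This is symmetric, since $r\equiv0$.
\end{proof}

\section{The Lie bialgebra of polydifferential operators}

Let $M$ be a manifold, $A=C^\infty(M,\kk)$, $\X$ the space of vector fields, and $T$ the Gerstenhaber algebra of polyvector fields. Let $D^n$ be the space of polydifferential operators $A^{\otimes n}\to A$ of finite order, with $D^0=A$, and let $m_0\in D^2$ be the product.

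The space $D[1]$ is a \emph{brace algebra}: $x\{y_1,\dots,y_n\}$ is the sum of all ordered insertions of the $y_i$ into $x$. We use the usual signs, for which $m_0\{x,y\}$ is the shifted cup product. For any brace algebra $V$, the tensor coalgebra $T^c(V)$ is a connected bialgebra \cite{GJ}, with the product
\begin{equation}\label{eq:brace}
(x_1|\cdots|x_p)(y_1|\cdots|y_q)=\sum\pm\bigl(y_1|\cdots|x_1\{y_{i+1},\dots\}|\cdots|x_p\{\dots\}|\cdots|y_q\bigr).
\end{equation}

This bialgebra is filtered. Let $\fil_n$ be the common kernel of the cooperations composed of copies of $\Delta$ and of at least $n+1$ copies of $\Delta-\Delta^{op}$. Words of length at most $n+1$ lie in $\fil_n$, and the product preserves $\fil$ because it is a morphism of coalgebras. By Theorem \ref{thm:deq}, $T^c(V)=H(L(V))$ for a filtered Lie bialgebra $L(V)\subset T^c(V)$, which is natural in $V$.

Let $\Lie(V)$ be the cofree conilpotent Lie coalgebra, i.e.\ the nonempty words modulo shuffles, with the cobracket $\Delta-\Delta^{op}$. We write its elements as $\la x_1|\cdots|x_n\ra$, and we write $\pr$ for projections to $V$. The next proposition is due to Tamarkin \cite{Ta} for the Etingof-Kazhdan functor. We prove it for the functor that we use.

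\begin{prop}\label{prop:L}
The morphism of Lie coalgebras $L(V)\to\Lie(V)$ cogenerated by $\pr$ is an isomorphism. Under it, $\ker\delta=V$ with the Gerstenhaber bracket, and the components of the bracket of $L(V)$ are universal compositions of braces. The element $\la x|y\ra$ corresponds to $\half\bigl((x|y)-(y|x)\bigr)\in T^c(V)$.
\end{prop}
\begin{proof}
Suppose first that the braces vanish, so that \eqref{eq:brace} is the shuffle product. Let $\mf l=\Lie(V)$ with zero bracket. The product of $H(\mf l)=S\mf l$ is undeformed, since a nontrivial iterated cobracket vanishes when all its outputs are symmetrized. By \eqref{eq:Delta}, the Lie coalgebra of indecomposables of $H(\mf l)$ is $\mf l$. The morphism of commutative Hopf algebras $H(\mf l)\to T^c(V)$ cogenerated by $\pr$ is thus bijective on indecomposables, hence bijective. So $L(V)=\mf l$.

In general, $L(V)$ is the image of the first Eulerian idempotent of $UL(V)$. This idempotent, the bracket and the cobracket are universal series in the structure maps of $T^c(V)$. On words of a given length they are finite sums of operations which permute letters and apply braces to groups of letters. On the associated graded for the length they agree with the operations for vanishing braces. This proves the first claim and the claim about components.

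The subalgebra of $T^c(V)$ generated by $V$ is cocommutative, so dequantization leaves it unchanged. This identifies the bracket on $V=\ker\delta$. Finally, $w=\la x|y\ra$ lies in $\fil_1$, so \eqref{eq:Delta} gives $\Delta w=w\otimes1+1\otimes w+\half\delta w$. Together with $\pr w=0$ this determines $w$.
\end{proof}

Let $L=L(D[1])$ and $L_+=L(D^{\geq1}[1])$, both with the differential $d=\ad_{m_0}$. The subalgebra $L_+\subset L$ is concentrated in degrees $\geq0$. Let $L_0\subset L$ be spanned by the words whose letters are functions, except for at most one vector field. The following is the argument of \cite{DTT}, adapted to $L$.

\begin{prop}\label{prop:L0}
A vector field $\xi$ acts on $L$, through $\ad_\xi$, by the Lie derivative of each letter. The subspace $L_0$ is a dg Lie sub-bialgebra, and its differential is the Harrison differential of the square-zero extension $A\oplus\X[-1]$. The map $\pr$ extends to a morphism of dg Gerstenhaber algebras $C(L_0)\to T$.
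\end{prop}
\begin{proof}
As $\xi$ has only one argument, \eqref{eq:brace} shows that the commutator with $\xi$ in $T^c(D[1])$ is the letterwise Lie derivative. By \eqref{eq:prim} it restricts to $\ad_\xi$ on $L$. This gives the first claim.

Clearly $L_0$ is a subcoalgebra. By cofreeness and the cocycle identity, the bracket and the differential on $L_0$ are determined by their projections to $D[1]$. A word in $L_0$ with $k$ functions has degree $-k$, while $D[1]$ lives in degrees $\geq-1$.

So $\pr[x,y]$ vanishes on two such words unless they contain at most one function in total. In that case one of them is a vector field, and the first claim applies. Thus $\pr[x,y]=[\pr x,\pr y]$ on $L_0$, and $L_0$ is closed under the bracket.

Similarly, $\pr d$ vanishes on words with more than two functions. It also vanishes on $A$ and $\X$. On words of length two it is the symmetrized cup product, by the last claim of Proposition \ref{prop:L}. The only other component is $c(f_1,f_2,\xi)=\pr d\la f_1|f_2|\xi\ra$. Being a composition of braces, it has the form
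$$c(f_1,f_2,\xi)=\kappa_1\,\xi(f_1)f_2+\kappa_2\,f_1\xi(f_2),$$
with constants independent of $M$. The equation $\pr d^2\la f_1|f_2|f_3|\xi\ra=0$ reads
\begin{align*}
0&=f_1c(f_2,f_3,\xi)-c(f_1f_2,f_3,\xi)+c(f_1,f_2f_3,\xi)-c(f_1,f_2,f_3\xi)\\
&=-\kappa_1\,\xi(f_1)f_2f_3+\kappa_2\,f_1f_2\xi(f_3).
\end{align*}
Hence $c=0$ and $d$ is the Harrison differential.

The multiplicative extension of $\pr$ preserves brackets. It annihilates the image of $d-\delta$, because the two terms cancel on words of length two and both vanish on other words.
\end{proof}

\section{Quasi-Poisson structures as twists}

Let $\g$ act on $M$ by $\rho:\g\to\X$. A \emph{$(\g,Z)$-quasi-Poisson structure} is an invariant bivector field $\pi$ with
$$\half[\pi,\pi]=-\rho(Z).$$
For $Z=\phi$ this is a $\g$-quasi-Poisson structure in the sense of \cite{LS}.

We want to move $\pi$ from $T$ to $C(L_+)$. An invariant bivector field need not be the image of an invariant element of $\X\otimes\X$, so we first complete the tensor products.

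For vector bundles $E_1,\dots,E_n$ on $M$, let $\Gamma(E_1)\hot\cdots\hot\Gamma(E_n)$ be the space of infinite jets, along the diagonal, of sections of $E_1\boxtimes\cdots\boxtimes E_n$ over $M^n$. The algebraic tensor product is dense in it for the adic topology. External products are continuous, and so are polydifferential operators applied to a group of factors. Taking the union over the orders of the operators, we obtain $D^{\hot n}$.

Let $\hC(L)$ and $\hC(L_0)$ be defined as $C(L)$ and $C(L_0)$, with all tensor products of letters completed. By Proposition \ref{prop:L} the operations extend by continuity. We obtain morphisms of dg Gerstenhaber algebras
\begin{equation}\label{eq:zig}
T\longleftarrow\hC(L_0)\longrightarrow\hC(L)\longleftarrow C(L_+),
\end{equation}
all equal to the identity on $\X$. In each of these algebras $x\in\g$ acts by the bracket with $\rho(x)$.

\begin{prop}\label{prop:qis}
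\begin{enumerate}
\item The inclusions $D^\g\to\hC(L)^\g$ and $(D^{\geq1})^\g\to C(L_+)^\g$ are quasi-isomorphisms.
\item If $\g$ preserves a linear connection on $TM$ then $\hC(L_0)^\g\to T^\g$ is a quasi-isomorphism.
\end{enumerate}
\end{prop}
\begin{proof}
1. Filter $\hC(L)^\g$ by the number $n$ of letters. The $n$-th graded piece is the complex
$$\bigl(\mathcal K(n)\otimes(D[1]^{\hot n})^\g\bigr)_{S_n},$$
where $\mathcal K(n)$ is the multilinear part of the Chevalley-Eilenberg complex of the cofree Lie coalgebra on $n$ generators. As $\mathcal K(n)$ is acyclic for $n>1$, only the piece $n=1$ contributes. The same argument applies to $C(L_+)$.

2. The complex is graded by the number $p$ of vector fields. For $p=0$ the argument of part 1 applies. Let $\tilde A$ be the part $p=0$ with a unit adjoined, and let $A^+=\kk\oplus A$.

The words with one vector field span the space $B=T^c(A[1])\otimes\X$ of words $\la f_1|\cdots|f_n|\xi\ra$. Up to a shift and $S_p$-coinvariants, the part with $p>0$ vector fields is $\tilde A\hot B^{\hot p}$. Filtering by the number of letters in the factors $B$ and arguing as in part 1, we see that the projection to $A^+\hot B^{\hot p}$ is a quasi-isomorphism on invariants. The latter complex is the completed tensor product, over $A^+$, of $p$ copies of the bar resolution of $\X$.

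Define $\sigma:\X\to A\hot\X$ by letting $\sigma(\xi)(x,y)\in T_yM$ be the parallel transport of $\xi(x)$ along the short geodesic from $x$ to $y$. This map is $\g$-equivariant, it is $A$-linear with respect to the first factor, and it is a section of the multiplication. The same formula applies it to one factor of any completed tensor product. If we write $\sigma(\xi)=\xi'\otimes\xi''$ then
$$f_0\otimes\la f_1|\cdots|f_n|\xi\ra\mapsto\pm f_0\otimes\la f_1|\cdots|f_n|\xi'|\xi''\ra$$
is an equivariant homotopy which contracts the bar resolution onto $\X$. It is linear over the first factor, so it is compatible with the differentials of the other copies of $B$. We apply it to the $p$ copies in turn; after $j$ steps the first factor has become $\Gamma(TM^{\otimes j})$. Hence $A^+\hot B^{\hot p}\to\Gamma(TM^{\otimes p})$ is an equivariant homotopy equivalence. Taking $\g$-invariants and $S_p$-coinvariants finishes the proof.
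\end{proof}

We shall use the standard lifting argument for Maurer-Cartan elements. In a dg Lie algebra with curvature $\theta$ these are the solutions of $\theta+dx+\half[x,x]=0$ of degree $1$.

\begin{lem}\label{lem:lift}
Let $f:\mf a\to\mf b$ be a morphism of curved dg Lie algebras, topologically free over $\kk\hh$, with curvature divisible by $\hbar^2$. Suppose that $\mf a/\hbar\mf a\to\mf b/\hbar\mf b$ is surjective on $H^1$ and injective on $H^2$. Let $y\equiv\hbar y_1$ mod $\hbar^2$ be a Maurer-Cartan element of $\mf b$, and let $x_1\in\mf a/\hbar\mf a$ be a cocycle with $f(x_1)$ cohomologous to $y_1$. Then $\mf a$ has a Maurer-Cartan element $x\equiv\hbar x_1$ mod $\hbar^2$.
\end{lem}
\begin{proof}
Suppose that $x$ solves the equation with an error $\hbar^nc$, and that $y=f(x)+\hbar^nv$. For $n=2$ we achieve this with $x=\hbar x_1$ after a gauge transformation of $y$. Modulo $\hbar$, the Bianchi identity gives $dc=0$ and the equation for $y$ gives $f(c)=-dv$. So $c=-dx'$ for some $x'$. Then $v-f(x')$ is a cocycle, so it equals $f(x'')+du$ with $dx''=0$. Add $\hbar^n(x'+x'')$ to $x$, and apply to $y$ the gauge transformation $\exp(\hbar^nu)$. The assumptions now hold for $n+1$.
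\end{proof}

\begin{thm}\label{thm:classical}
Let $\pi$ be a $(\g,Z)$-quasi-Poisson structure on $M$, and suppose that $\g$ preserves a linear connection. Then $L_+$ has a classical twist $\Pi\equiv\hbar a_1$ mod $\hbar^2$, where $a_1\in D^2$ and
$$a_1(f_1,f_2)-a_1(f_2,f_1)=\pi(df_1,df_2).$$
\end{thm}
\begin{proof}
Take the invariants in \eqref{eq:zig}. In each of the four algebras $\rho(Z)$ is closed, and it is central by the Leibniz rule. Adjoining $\hbar$ and shifting the degrees, we get morphisms of dg Lie algebras with curvature $\hbar^2\rho(Z)$. The first of them contains the Maurer-Cartan element $\hbar\pi$.

By Proposition \ref{prop:qis} and Lemma \ref{lem:lift}, there is a Maurer-Cartan element of $\hC(L_0)^\g\hh$ whose leading coefficient $\Pi_1$ projects to $\pi$. In $\hC(L)^\g$ the cocycle $\Pi_1$ is cohomologous to an invariant Hochschild cocycle $a_1\in D^2$. The map $C(L_+)^\g\to\hC(L)^\g$ is bijective on cohomology in degrees $2$ and $3$, so the lemma now gives $\Pi$.

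To identify $a_1$ we may forget the action. Write $\pi$ as a finite sum $\sum\xi_i\wedge\eta_i$. By Proposition \ref{prop:qis} for $\g=0$, the cocycle $\Pi_1$ is cohomologous to the sum of products $\sum\xi_i\cdot\eta_i\in C(L_0)$. In $C(L)$ we have
$$(d-\delta)\la\xi|\eta\ra=\half\,m_0\circ(\xi\otimes\eta-\eta\otimes\xi)-\xi\cdot\eta.$$
So $a_1$ differs from $\pi/2$ by a Hochschild coboundary, and such coboundaries are symmetric.
\end{proof}

\section{Deformation quantization of quasi-Poisson manifolds}

\begin{defn}[\cite{EE1}]
Let $\Psi$ be an associator for $Z$. A \emph{deformation quantization} of a $(\g,Z)$-quasi-Poisson manifold $(M,\pi)$ is a series $m=m_0+\hbar m_1+\cdots$ of invariant bidifferential operators such that $m_1(f_1,f_2)-m_1(f_2,f_1)=\pi(df_1,df_2)$ and
\begin{equation}\label{eq:assoc}
m\circ(m\otimes1)=m\circ(1\otimes m)\circ\Psi.
\end{equation}
\end{defn}

Formula \eqref{eq:brace} makes $K=T^c(A[1])$ a module coalgebra over $H(L_+)=T^c(D^{\geq1}[1])$. Here $x\{f_1,\dots,f_n\}$ is the value of $x$ on these functions, or zero if $x$ has a different number of arguments. Let $K_n\subset K$ be the span of words of length $n$. Elements of degree $0$ preserve each $K_n$ and act on $K_1$ by differential operators. Elements of degree $1$ map $K_n$ to $K_{n-1}$ and act on $K_2$ by bidifferential operators.

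\begin{prop}\label{prop:star}
If $(\alpha,J)$ is a quantum twist of $L_+$ for $\Psi$ then
$$m=(m_0+\alpha)\circ J^{-1}:A\otimes A\to A\hh$$
is a series of invariant bidifferential operators satisfying \eqref{eq:assoc}. If $\alpha\equiv\hbar a_1$ and $J\equiv1+\hbar J_1$ mod $\hbar^2$, then $m_1=a_1-m_0\circ J_1$.
\end{prop}
\begin{proof}
Only \eqref{eq:assoc} needs a proof. On $K\hh$ put $\Delta'=J\Delta$, and let $\partial$ be the action of $m_0+\alpha$. The components $\Delta'_{p,q}:K_{p+q}\to K_p\otimes K_q$ are invertible. By \eqref{eq:qtw}, $\partial$ is a coderivation of $\Delta'$ with $\partial^2=0$, and $\Psi(\Delta'\otimes1)\Delta'=(1\otimes\Delta')\Delta'$. With $\mu=\partial\circ(\Delta'_{1,1})^{-1}$ we obtain on $K_3$
$$0=\partial^2=\bigl(\mu(\mu\otimes1)+\mu(1\otimes\mu)\Psi\bigr)(\Delta'_{1,1}\otimes1)\Delta'_{2,1}.$$
Removing the shift turns $\mu$ into $m$ and this equation into \eqref{eq:assoc}.
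\end{proof}

\subsection{Drinfeld associators}

\begin{thm}\label{thm:main}
Let $t\in(S^2\g)^\g$ and let $\Phi$ be any Drinfeld associator. Let $M$ be a $\g$-quasi-Poisson manifold such that $\g$ preserves a linear connection on $TM$. Then $M$ has a deformation quantization with the associator $\Phi(\hbar t^{1,2},\hbar t^{2,3})$.
\end{thm}
\begin{proof}
Theorem \ref{thm:classical} gives a classical twist, Theorem \ref{thm:twist} a quantum twist, and Proposition \ref{prop:star} a star product. As $J_1$ is symmetric, the commutator of $m_1$ is that of $a_1$, which is $\pi$.
\end{proof}

\begin{cor}\label{cor:main}
Every quasi-Poisson manifold of a Lie group which acts properly, and in particular of a compact group, has a deformation quantization. So does every quasi-Poisson algebra obtained by fusion and reduction from $C^\infty(M\times M')$, where $M$ is as in Theorem \ref{thm:main} and $M'$ has zero bracket and coisotropic stabilizers.
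\end{cor}
\begin{proof}
A proper action preserves a Riemannian metric. On $M\times M'$ take the tensor product of the star product of $M$ with the original product of $M'$. It satisfies \eqref{eq:assoc} because $\Phi$ is group-like. Now apply \cite[Theorem 3]{LS}.
\end{proof}

\subsection{The conjecture of Enriquez and Etingof}

A general $Z$ does not come from any $t$. The conjecture in \cite[Section 4]{EE1} states that a $(\g,Z)$-quasi-Poisson manifold can be quantized if it is a principal bundle for the simply connected group of $\g$. Such an action is proper, so the conjecture is a special case of the following theorem.

\begin{thm}\label{thm:EE}
For every $Z\in(\bigwedge^3\g)^\g$ there is an associator $\Psi$, depending only on $(\g,Z)$, with which every $(\g,Z)$-quasi-Poisson manifold with an invariant linear connection has a deformation quantization.
\end{thm}

We need a substitute for Theorem \ref{thm:twist}, and we obtain it from a universal example. All Lie bialgebras in this subsection are in degrees $\geq0$ and come with a map from $\g$.

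For $H=H(\h)$ let $\Omega(H)=\bigoplus_{n\geq1}H^{\otimes n}[-n]$ be the cobar complex. Consider right $H\hh$-modules with a commuting action of $\g$, with the associativity constraint $\Psi$. The endomorphism operad of the object $H\hh$ consists of the morphisms to its tensor powers, i.e.\ of the spaces $(H^{\otimes n})^\g\hh$. So $\Omega(H)^\g[1]\hh$ is a dg Lie algebra, and its Maurer-Cartan equation for $\alpha+J$ is \eqref{eq:qtw}. Twisting by $J=1\otimes1$ gives a curved dg Lie algebra $\Omega_\Psi(H)$, which reduces modulo $\hbar$ to the cobar complex. Its Maurer-Cartan elements divisible by $\hbar$ are the quantum twists.

For a dg Gerstenhaber algebra $E$ in degrees $\geq1$, the Harrison complex $\Lie(E[1])$ is a dg Lie bialgebra, filtered by the length minus one. The only component of its bracket is the bracket of $E$. Put $\h'=\Lie(C(\h)[1])$. The inclusion $\h\subset C(\h)[1]$ cogenerates a morphism of dg Lie bialgebras $\iota:\h\to\h'$; this morphism also appears in \cite{Ha}.

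\begin{lem}\label{lem:iota}
The map $\iota$ is a $\g$-equivariant homotopy equivalence of complexes. Any morphism $\h_1\to\h_2$ with this property induces a quasi-isomorphism $\Omega(H(\h_1))^\g\to\Omega(H(\h_2))^\g$.
\end{lem}
\begin{proof}
The part of $\h'$ with at least two factors from $\h$ is a subcomplex complementary to $\iota(\h)$. The Harrison homology of a free commutative algebra is its space of generators. So on this subcomplex the Harrison part of the differential has a contraction $s$, natural in the graded vector space $\h$. By naturality $s$ is equivariant and anticommutes with the part of the differential that comes from $d$. The remaining part comes from $\delta$ and lowers the filtration induced from $\h$. The anticommutator of $s$ with the whole differential is therefore invertible, and the subcomplex is equivariantly contractible.

For the second claim, $H(\h)=S\h$ as a complex of $\g$-modules. So the morphism is an equivariant homotopy equivalence on each column $H^{\otimes n}$ of the cobar complex, which is a first quadrant double complex.
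\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:EE}]
Let $\mf p$ be the free Lie algebra on a generator $p$ of degree $1$. It is spanned by $p$ and $[p,p]$. Let $\mf u=\g\oplus\mf p$, with zero cobracket and with $dp=-\half[p,p]$. Since $Z$ is central in $C(\mf u)$, we can deform the differential of $C(\mf u)$ over $\kk[\![z]\!]$ to
$$dp=-\half[p,p]-zZ.$$
This deforms the differentials of $\mf u'$ and of $H(\mf u')$.

Modulo $z$, the pair $(\alpha,J)=(p,1)$ solves \eqref{eq:qtw} in $H(\mf u')$ with $\Psi=1$. Twisting by this solution replaces $d$ with $d+\ad_p$. The complex $(\mf p,d+\ad_p)$ is acyclic, so Lemma \ref{lem:iota} applies to $\g\to\mf u\to\mf u'$ with the twisted differentials. The twisted complex $\Omega(H(\mf u'))^\g$ is thus quasi-isomorphic to $\Omega(U\g)^\g$. In particular, its cohomology in degree $3$ is $(\bigwedge^3\g)^\g$.

There is a universal series $\mathcal E(Z')=1+Z'/6+\cdots$, whose further terms have degree at least $2$ in $Z'\in(\bigwedge^3\g)^\g$, satisfying the pentagon and counit axioms (\cite[Proposition 3.10]{Dr}, \cite[Section 5.1]{EE1}). We look for a solution of \eqref{eq:qtw} extending $(p,1)$, with
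$$\Psi=\mathcal E(zZ_1+z^2Z_2+\cdots).$$
Suppose that we have one modulo $z^n$. By the Bianchi identity, the error at order $z^n$ is a cocycle of degree $3$ in the twisted complex. The choice of $Z_n$ changes this error by $\pm Z_n/6$. We choose $Z_n$ so that the error is exact, and then remove it by correcting $\alpha$ and $J$ at order $z^n$. This constructs $\Psi$, independently of any manifold. From now on $z=\hbar^2$.

Let $M$ be as in the theorem, and let $\Pi$ be given by Theorem \ref{thm:classical}. By \eqref{eq:ctw}, $\rho$ and $p\mapsto\Pi$ define a morphism from the deformed dg Gerstenhaber algebra $C(\mf u)[\![z]\!]$ to $C(L_+)\hh$. It takes the universal solution to a quantum twist of $L_+'$ with $\alpha\equiv\hbar\,\iota(a_1)$ and $J\equiv1$ mod $\hbar^2$. By Lemma \ref{lem:iota} we can apply Lemma \ref{lem:lift} to $\Omega_\Psi(H(L_+))\to\Omega_\Psi(H(L_+'))$. We get a quantum twist of $L_+$ with $\alpha\equiv\hbar a_1$ and $J\equiv1$. Proposition \ref{prop:star} then gives a star product with commutator $\pi$ which satisfies \eqref{eq:assoc}.

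It remains to see that $Z_1=Z$. Antisymmetrizing the $\hbar^2$-term of \eqref{eq:assoc} gives $\half[\pi,\pi]=-\rho(Z_1)$, as in \cite[Proposition 3]{LS}. So $\rho(Z_1)=\rho(Z)$ on every $M$ as in the theorem. By \cite[Sections 2.4 and 3.2]{EE1} there is a $(\g,Z)$-quasi-Poisson structure on $U\times G$, where $U$ is a neighbourhood of $0\in\g^*$ and $G$ acts by left translations. This action is free and proper, so $Z_1=Z$.
\end{proof}

\begin{rem}
The associator in Theorem \ref{thm:EE} cannot be arbitrary. Let $\g=\mathbb R^3$ act on itself, with $Z=0$, $\pi=0$ and $\Psi=\exp(\hbar^3e_1\wedge e_2\wedge e_3)$. An invariant star product has constant coefficients. Taking logarithms in \eqref{eq:assoc} would make $e_1\wedge e_2\wedge e_3$ exact in $\Omega(U\g)$, which it is not.
\end{rem}

\subsection{Poisson actions}

Let $G$ be a Poisson-Lie group acting on a Poisson manifold $(M,\pi)$ by a Poisson action. We choose the sign of the cobracket $\delta_\g$ so that $[\rho(x),\pi]=\rho(\delta_\g x)$. Let $U_\hbar\g=H(\g,\hbar\delta_\g)$ be the quantization from Section \ref{sec:twists}.

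\begin{thm}\label{thm:actions}
If the action is proper then there are a star product quantizing $\pi$, and an action of $U_\hbar\g$ by differential operators deforming $\rho$, which make $C^\infty(M)\hh$ a $U_\hbar\g$-module algebra.
\end{thm}
\begin{proof}
The cocycle $\delta_\g$ integrates to an affine action of $G$ on $\bigwedge^2\g$. By properness and averaging there is an equivariant map $f:M\to\bigwedge^2\g$; infinitesimally, $\rho(x)f+\ad_xf=\delta_\g x$. Write $f=\sum_{i<j}f^{ij}e_i\wedge e_j$ and put
$$r_0=\sum_{i<j}\bigl(f^{ij}\rho(e_i)\bigr)\wedge\rho(e_j)\in\textstyle\bigwedge^2_\kk\X.$$
This is a closed element of each algebra in \eqref{eq:zig}, and $[\rho(x),r_0]=\rho(\delta_\g x)$. It follows that $[r_0,\cdot\,]$ preserves the invariants, and by the co-Jacobi identity $[r_0,r_0]$ is invariant.

We repeat the proof of Theorem \ref{thm:classical}, adding $\hbar[r_0,\cdot\,]$ to the differentials and using the curvature $\half\hbar^2[r_0,r_0]$. The Maurer-Cartan element $\hbar(\pi-r_0)$ of $T^\g\hh$ gives an invariant element $\Pi\equiv\hbar a_1$ of $C(L_+)\hh$, where the commutator of $a_1$ is $\pi-r_0$. Write $m_0+\hbar r_0+\Pi=b+r$. Then \eqref{eq:split} holds with $\phi=0$, and
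$$[\rho(x),b]=0,\qquad\ad_{\rho(x)}r=\hbar\,\rho(\delta_\g x).$$
So $\rho$ and $\partial\mapsto b$ define a morphism of Lie bialgebras from $(\g,\hbar\delta_\g)\oplus\kk\partial$ to $L_+\hh$ with the twisted cobracket $\delta+\ad r$.

Let $Y$ be the dimodule from the proof of Theorem \ref{thm:twist}, with $R=r$. By the remark on twists in \cite{Se}, $F(Y\otimes Y)$ is the quantization of the twisted Lie bialgebra, and $N=F(Y\otimes Q)$ is a bimodule coalgebra over $F(Y\otimes Y)$ and $H(L_+)$. Thus $U_\hbar\g$ and $\partial$ act on $N$ and commute with each other. Define $\alpha$ and $J$ as before, and define $\psi:U_\hbar\g\to H(L_+)\hh$ by $u\cdot e=e\cdot\psi(u)$.

Then \eqref{eq:qtw} holds with $\Psi=1$. The map $\psi$ is a morphism of algebras deforming $\rho$, its image commutes with $m_0+\alpha$, and $(\psi\otimes\psi)(\Delta u)\,J=J\,\Delta\psi(u)$. So $m=(m_0+\alpha)\circ J^{-1}$ is associative, by the proof of Proposition \ref{prop:star}, and it is $U_\hbar\g$-equivariant. As before $\alpha\equiv\hbar a_1$, and \eqref{eq:J1} gives $J_1=-r_0/2$. The commutator of $m_1$ is therefore $(\pi-r_0)+r_0=\pi$.
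\end{proof}

\subsection{Actions without an invariant connection}

Enriquez and Etingof \cite{EE1} credit Fronsdal with the observation that invariant star products need not exist. Here is an elementary example of this kind.

\begin{example}\label{ex:no}
Let $M=\mathbb R^2$ and $\pi=\partial_x\wedge\partial_y$. Let $\g$ be spanned by $\partial_x$, $\partial_y$, $x\partial_y$ and $x^2\partial_y$, with $t=0$.

An invariant star product has constant coefficients, so the logarithm of its symbol is a series of polynomial $2$-cocycles of the additive group $\kk^2$. Such a cocycle is cohomologous to a skew bilinear form. Hence an operator $e^{S(\partial_x,\partial_y)}$, with $S=O(\hbar)$, conjugates the star product to the Moyal product with a parameter $\kappa=\hbar+O(\hbar^2)$. This conjugation fixes $\partial_y$ and takes $x$ to $x+S'$, where $S'$ has constant coefficients.

So $(x+S')\partial_y$ and $(x+S')^2\partial_y$ are derivations of the Moyal product. Since $x\partial_y$ is a derivation, so is $S'\partial_y$, which forces $S'$ to be a scalar. Then $x^2\partial_y$ is a derivation. This is impossible: $x^2\partial_y+\frac{\kappa^2}{12}\partial_y^3=\kappa^{-1}[x^3/3,\cdot\,]$ is a derivation, and $\partial_y^3$ is not.

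The example persists with a non-degenerate $t$. Replace $\g$ with $\g\ltimes\g^*$, let $\g^*$ act trivially, and take the canonical $t$. Then $\Phi_t$ acts as $1$.
\end{example}

\end{document}
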